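\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Der}{Der}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Def}{Def}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\Rees}{Rees}
\DeclareMathOperator{\gr}{gr}
\newcommand{\sO}{\mathcal O}
\newcommand{\sH}{\mathcal H}
\newcommand{\sR}{\mathcal R}
\newcommand{\sB}{\mathcal B}
\newcommand{\sX}{\mathcal X}
\newcommand{\m}{\mathfrak m}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\Gm}{\mathbb G_m}
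\newcommand{\pd}{\partial}
\newcommand{\s}{\sigma}
\newcommand{\vp}{\varpi}
\newcommand{\ve}{\varepsilon}

\begin{document}
\title{Versality and a Torelli theorem for Brieskorn's\\ Weyl group covers in all characteristics}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

A family of surfaces with rational double points (RDPs) acquires, locally, a simultaneous resolution after a finite base change. In characteristic zero Brieskorn [Br70] identified the base change for a miniversal family: it is the quotient $\mathfrak t\to\mathfrak t/W$ of a Cartan subalgebra by the Weyl group. Artin [Ar74] constructed the corresponding finite morphism $R\to S$ for every rational surface singularity in every characteristic; its image is the Artin component of the deformation space $S$. Shepherd-Barron [SB21] proved the conjecture of Burns and Rapoport [BR75] in this generality: the Weyl group $W$ of the configuration of $(-2)$-curves acts on $R$, and $R/W$ is the normalization of the Artin component.

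That theorem identifies the Galois group, but not the cover. In characteristic $2$, for instance, there are five singularities of type $E_8$, and their covers have five different dimensions. Here we determine exactly which covers occur, and show that a family of RDPs is determined by its cover.

Fix a connected Dynkin diagram of type $ADE$. An RDP is \emph{marked} if its exceptional curves are projective lines labelled by the nodes. The simultaneous resolutions of a formal family $X$ of marked RDPs over a complete local ring $A$ are parametrized by a finite $A$-algebra $\sR(X)$. It is an example of what we call a \emph{cameral algebra} (Definition \ref{cameral}): a local $A$-algebra, free of rank $\#W$, with a subalgebra of index two for each node, subject to braid relations and a non-degeneracy condition. The definition mentions neither surfaces nor algebraic groups.

\begin{theorem} \textup{(= Theorem \ref{torelli})}
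Suppose that $A$ is any complete Noetherian local ring, with any residue field. Then $X\mapsto\sR(X)$ is a bijection from isomorphism classes of marked families of RDPs over $A$ to isomorphism classes of cameral $A$-algebras. Moreover, every isomorphism $\sR(X_1)\cong\sR(X_2)$ is induced by an isomorphism $X_1\cong X_2$.
\end{theorem}

\begin{theorem} \textup{(= Theorem \ref{versal})}
The cover $R\to S$ attached to a miniversal deformation of a marked RDP is the miniversal deformation of its own closed fibre, regarded as a cameral algebra.
\end{theorem}

One consequence is a converse to the theorem of [SB21].

\begin{corollary} \textup{(= Corollary \ref{converse})}
Suppose that $W$ acts effectively on a complete regular local ring $B$, fixing a coefficient ring, that $B^W$ is regular and that only the identity and reflexions fix a divisor pointwise. Then $B$ is $W$-equivariantly isomorphic to $\sR(X)$ for a unique marked family $X$ over $B^W$.
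\end{corollary}

Another is that in every characteristic the cover can be constructed from the simple group $G$ of the given type, although the linear action on $\mathfrak t$ no longer suffices. Let $X_0$ be the standard weighted homogeneous RDP, such as $x^2+y^3+z^5=0$, and let $P_J$ run over the standard parabolic subgroups of $G$.

\begin{corollary} \textup{(= Corollary \ref{flag})}
Over any field $k$ the diagram of finite algebras $J\mapsto H^*(G/P_J,k)$ has unobstructed flat deformations. Its miniversal deformation is the diagram $J\mapsto R/W_J$ attached to the miniversal deformation of $X_0$.
\end{corollary}

For general rational singularities the conclusion of [SB21] is sharpened as follows.

\begin{theorem} \textup{(= Theorem \ref{rational})}
The Artin component is formally smooth over the coefficient ring, so that it is equal to $R/W$. The cover $R\to R/W$ is cameral, and is a versal deformation of its closed fibre.
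\end{theorem}

We turn to the relation with earlier work. Besides [SB21], on which we rely, the closest results are the constructions of the cover inside a simple group or its Lie algebra. These were extended to good characteristic by Slodowy [Sl80] and Shepherd-Barron [SB01], and to mixed characteristic with $p>5$ by Kountouridis [Ko]. In bad characteristic the unipotent variety exhibits only one RDP of each type; for $E_8$ it is identified in [GS]. Over $\mathbb C$, Wirthm\"uller [Wi80] recovered singularities from the discriminants of their versal deformations.

The word ``cameral'' comes from Donagi and Gaitsgory [DG02]; see also [De]. They work in characteristic zero and \emph{define} a cameral cover to be locally a pull-back of $\mathfrak t\to\mathfrak t/W$, so that versality is built in. Our axioms are instead modelled on the divided differences of [BGG73], [Dm73] and [KK86], and on their variants for formal groups [HMSZ14]. The passage from RDPs to rational singularities, including the smoothness of the Artin component, follows the method of Wahl [Wa79] and Lipman [Li79]; the new assertion there is versality. We do not obtain closed formulae for the action of $W$.

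The proof has two halves. First, the deformations of the closed fibre of $R\to S$ are controlled by the Coxeter complex with coefficients in the $1$-forms on the quotients $R/W_J$. In characteristic zero this complex is exact by semisimplicity. The smoothness of the critical locus lets us shorten it by one term, which is just enough for the acyclicity lemma to carry exactness into characteristic $p$. Second, every cameral algebra over a field degenerates canonically to the cohomology of the flag variety, and every marked RDP degenerates to $X_0$. This makes the infinitesimal result global.

Throughout, $k$ is a field, and $\Lambda$ is $k$ if $\operatorname{char}k=0$ and a Cohen ring of $k$ otherwise. A \emph{base ring} is a complete Noetherian local $\Lambda$-algebra with residue field $k$. Every complete Noetherian local ring, of equal or mixed characteristic, has such a structure.

\section{Cameral algebras}

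Let $\Sigma$ be the set of nodes of a Dynkin diagram of type $ADE$; until Section \ref{degen} it need not be connected. Put $r=\#\Sigma$. Let $\s_i$ be the simple reflexions, $\ell$ the length function and $W_J$, for $J\subseteq\Sigma$, the standard parabolic subgroups of $W$.

\begin{definition}\label{cameral}
A \emph{cameral algebra} over a base ring $A$ is a local $A$-algebra $B$ with residue field $k$, free of rank $\#W$, together with $A$-subalgebras $B_i$ for $i\in\Sigma$, such that the following hold, where $\sH_i=\End_{B_i}(B)$.
\begin{itemize}
\item[(C1)] $B$ is free of rank $2$ over each $B_i$.
\item[(C2)] $\sH_i\sH_j\sH_i=\sH_j\sH_i\sH_j$ if $i,j$ are adjacent, and $\sH_i\sH_j=\sH_j\sH_i$ otherwise.
\item[(C3)] The $\sH_i$ generate the ring $\End_A(B)$.
\end{itemize}
Products denote additive spans. Isomorphisms must preserve each $B_i$.
\end{definition}

Assume (C1). Choose $\vp_i\in\m_B$ with $B=B_i\oplus B_i\vp_i$, and define $\pd_i(u+v\vp_i)=v$ for $u,v\in B_i$. Then $\sH_i=B\oplus B\pd_i$ and $\pd_i^2=0$. Write $\s_i$ also for the conjugation of the quadratic $B_i$-algebra $B$, and put $\alpha_i=\vp_i-\s_i\vp_i\in\m_B$. Then $1-\s_i=\alpha_i\pd_i$ and
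\begin{equation}\label{leibniz}
\pd_i(uv)=\pd_i(u)\s_i(v)+u\,\pd_i(v)=\pd_i(u)v+u\,\pd_i(v)-\alpha_i\pd_i(u)\pd_i(v).
\end{equation}
If $\alpha_i$ is not a zero-divisor then $B_i=B^{\s_i}$, so that in this case the cameral structure is determined by the involutions.

Fix a reduced word for each $w\in W$ and let $\pd_w$ be the corresponding product of the $\pd_i$. Let $\sH_{\le n}$ be the sum of $B$ and all products of at most $n$ of the $\sH_i$, let $\sH_J$ be the ring generated by $B$ and the $\sH_i$ with $i\in J$, and let $e:B\to k$ be the residue map.

\begin{lemma}\label{basis}
Assume \textup{(C1)}.

\textup{(i)} As a left $B$-module, $\sH_{i_1}\cdots\sH_{i_n}$ is spanned by the subwords of $\pd_{i_1}\cdots\pd_{i_n}$.

\textup{(ii)} If \textup{(C2)} holds then $\sH_{\le n}=\sum_{\ell(w)\le n}B\pd_w$ and $\sH_J=\sum_{w\in W_J}B\pd_w$. In this case \textup{(C3)} holds if and only if the $\pd_w$ are a $B$-basis of $\End_A(B)$, or equivalently the $e\pd_w$ are a $k$-basis of $\Hom_A(B,k)$.
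\end{lemma}
\begin{proof}
(i) follows by induction from $\sH_iB=\sH_i=B+B\pd_i$. By (C2) the product attached to a reduced word for $w$ depends only on $w$. If $\ell(w\s_i)<\ell(w)$ then $w$ has a reduced word ending in $i$, and $\sH_i\sH_i=\sH_i$. So the product attached to any word is also attached to a reduced word, no longer and involving no new letters. This gives the spanning statements, by induction on length. Finally, $\End_A(B)$ is a free left $B$-module of rank $\#W$ whose reduction is $\Hom_A(B,k)$.
\end{proof}

In particular, cameral algebras are stable under change of base ring. Put $B_J=\bigcap_{i\in J}B_i$ and $B_\emptyset=B$.

\begin{lemma}\label{parabolic}
A cameral algebra $B$ is free of rank $\#W_J$ over $B_J$, with a basis containing $1$. The formation of $B_J$ commutes with base change, and $B_\Sigma=A$.
\end{lemma}
\begin{proof}
We use the argument of the Jacobson--Bourbaki theorem. Choose $b_v\in B$ for $v\in W_J$, with $b_1=1$, such that $e\pd_w(b_v)=\delta_{vw}$ for $v,w\in W_J$. The matrix $(\pd_wb_v)$ is invertible, so $\sH_J$ has a $B$-basis $(D_v)$ with $D_v(b_w)=\delta_{vw}$. Every $D\in\sH_J$ equals $\sum D(b_v)D_v$. Taking $D=\pd_iD_w$ with $i\in J$ shows that $D_w(B)\subseteq B_J$, and taking $D=1$ gives $b=\sum b_vD_v(b)$. The $D_v$ are $B_J$-linear, so the $b_v$ are a basis. Also $B_J$ is the image of the projector $D_1$, whose construction commutes with base change. The last statement follows by comparing ranks.
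\end{proof}

\begin{lemma}\label{criterion}
Suppose that $W$ acts effectively on a regular base ring $B$ by $\Lambda$-automorphisms, that $A=B^W$ is regular, and that every non-trivial element of the inertia group of a prime of height one is a reflexion. Then $B$, with the subalgebras $B^{\s_i}$, is a cameral $A$-algebra.
\end{lemma}
\begin{proof}
$B$ is finite over $A$, so is free of rank $\#W$. The inertia groups in question have order at most $2$, since a product of two reflexions is not a reflexion. For a reflexion $\s$ let $a_\s$ be a greatest common divisor of the elements $b-\s b$. The different of a quadratic extension with generator $y$ is $(y-\s y)$, so the different of $B/A$ is generated by $\prod a_\s$. The discriminant is its norm. Hence, if $(b_j)$ is an $A$-basis of $B$, then $\det(w(b_j))$ is a unit times $\prod a_\s^{\#W/2}$.

Put $\delta_i=a_{\s_i}^{-1}(1-\s_i)\in\End_A(B)$, and define $\delta_w$ by any choice of reduced words. Over the fraction field $K$ of $B$, the operator $\delta_w$ is a combination of $w$ and shorter elements. The coefficient of $w$ is a unit times $\prod a_\s^{-1}$, the product over the reflexions with $\ell(\s w)<\ell(w)$. Each $\s$ occurs for half of the elements $w$. So $\det(\delta_w(b_j))$ is a unit, and the $\delta_w$ are a $B$-basis of $\End_A(B)$.

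In particular $\delta_i(\vp_i)$ is a unit for some $\vp_i\in\m_B$, and we may take $a_{\s_i}=\vp_i-\s_i\vp_i$. Then $\delta_i(b)$ and $b-\vp_i\delta_i(b)$ are $\s_i$-invariant. This proves (C1), with $\pd_i=\delta_i$, and (C3). Each side of a relation in (C2) lies in
$$\End_A(B)\cap\sum_{w\in W_{\{i,j\}}}Kw=\bigoplus_{w\in W_{\{i,j\}}}B\delta_w,$$
and is equal to it, as one sees by choosing the appropriate word for the longest element of $W_{\{i,j\}}$.
\end{proof}

\section{Simultaneous resolution}\label{simul}

A \emph{marked RDP} over $k$ is a disjoint union $X_s$ of schemes $\Spec k[[x,y,z]]/(f)$, one for each component of the diagram, with a resolution that is geometrically the minimal resolution of RDPs. Its exceptional curves $E_i$ are required to be copies of $\PP^1_k$, labelled by $\Sigma$ so that the diagram is their dual graph. A \emph{marked family} $X$ over a base ring $A$ is a formal deformation of a marked RDP. Its components have the form $\Spec A[[x,y,z]]/(F)$.

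Consider the functor, on Artinian base rings $A'$ over $A$, of isomorphism classes of proper morphisms $\widetilde X\to X\otimes_AA'$ with $\widetilde X$ flat over $A'$ that lift the minimal resolution. We write $\sR(X)$ for the $A$-algebra that pro-represents it. This algebra exists by the following theorem, applied to an algebraization of a versal family, and it commutes with base change. We use the standard fact that a modification can be constructed on the formal completion along its centre [Ar70], so that resolutions depend only on the completion along the singular locus.

\begin{theorem}[Artin, Shepherd-Barron]\label{known}
Suppose that $\sX\to U$ is a flat family of affine surfaces with RDPs, of finite type over $\Lambda'=\Lambda$ or $k$, whose singular locus is finite over $U$.

\textup{(i)} The functor of simultaneous minimal resolutions is an algebraic space $\Res_{\sX/U}$, locally of finite type. The map $\Res_{\sX/U}\to U$ is bijective on geometric points and is an isomorphism away from the discriminant.

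\textup{(ii)} Suppose that $U$ is smooth over $\Lambda'$ and that the family is versal at a $k$-point $s$ where the singularities are marked. Then the henselization $R^h\to U^h$ of this map at $s$ is finite, $R^h$ is formally smooth over $\Lambda'$, and $W$ acts effectively on $R^h$ with quotient $U^h$. The fixed locus of $\s_i$ is the divisor $D_i$ along which $E_i$ survives. The $D_i$ are smooth and transverse relative to $\Lambda'$.
\end{theorem}

Part (i) is in [Ar74], and (ii) is the main theorem of [SB21, \S2].

From here to the end of Section \ref{versality} fix a marked RDP $X_s$. Let $X\to S$ be its miniversal deformation over $\Lambda$, and put $\sO=\sR(X)$ and $R=\Spec\sO$. Each component of $X$ has an equation
$$F=\tilde f+\sum t_jg_j,$$
where $\tilde f$ lifts $f$ and $g_1=1,g_2,\dots$ lift a basis of the Tjurina algebra of $f$. Different components use different parameters, and $\sO_S$ is the power series ring over $\Lambda$ in all of them. The \emph{critical locus} $C$ is defined by $F=F_x=F_y=F_z=0$. It is finite over $S$; let $\Delta$ be its reduced image.

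\begin{lemma}\label{critical}
Each component of $C$ is formally smooth over $\Lambda$, of dimension $\dim S-1$. So $\Delta$ is a divisor, flat over $\Lambda$. Its inverse image in $R$ is the union of the fixed divisors of the reflexions.
\end{lemma}
\begin{proof}
The equation $F=0$ eliminates $t_1$. Suppose that the linear parts of $F_x,F_y,F_z$ are dependent over $k$. Then there is a non-zero constant vector field $v$ in $x,y,z$ such that $vf$ has no linear part and every $(vg_j)(0)$ is zero. The functional $g\mapsto(vg)(0)$ then kills the Tjurina ideal and every $g_j$, so is zero, which is absurd.

Thus each component of $X_s$ contributes one irreducible component to $\Delta$. This component is the image of $D_i$, for any corresponding node $i$, and $W$ is transitive on the divisors above it.
\end{proof}

After replacing an algebraic model by an \'etale neighbourhood $U$ of $s$, we can assume that $R\to S$ is the completion of a finite flat cover $R_U\to U$ with an action of $W$ and quotient $U$, where $R_U$ is \'etale over $\Res_{\sX/U}$. We can also assume that the family is versal everywhere and that the description of the discriminant and its inverse image in Lemma \ref{critical} holds over $U$.

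\begin{lemma}\label{inertia}
Suppose that $q\in R$ has codimension $c$ in its fibre over $\Spec\Lambda$. Then its inertia group $W_q$ is generated by at most $c$ reflexions.
\end{lemma}
\begin{proof}
Since $R\to R_U$ is flat it is enough to treat points of $R_U$. Let $K$ be an algebraic closure of $k(q)$ and $\bar q$ the resulting closed point of $R_U\otimes K$. The cover $R_U\otimes K\to U\otimes K$ is generically a $W$-torsor, so its henselization at $\bar q$ is Galois with group $W_q$. Now apply Theorem \ref{known}(ii) over $K$ to the fibre at $\bar q$. It shows that $W_q$ is generated by $m$ involutions, for some $m$, whose fixed loci are transverse divisors lying over the discriminant. The closure of $q$ in its fibre is fixed by $W_q$, so $m\le c$.

In particular the inertia group of any divisor in $R_U\otimes K$ has order at most $2$. Each of the $m$ divisors is fixed by a reflexion, by Lemma \ref{critical}. So the $m$ involutions are reflexions.
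\end{proof}

By Lemmas \ref{criterion} and \ref{inertia}, $\sO$ is a cameral $\sO_S$-algebra. The element $\alpha_i$ defines the fixed scheme of $\s_i$. Since the generic point of $D_i$ has characteristic zero, $\alpha_i$ is a reduced equation for $D_i$. By base change, a classifying map for any deformation $Y$ of $X_s$ makes $\sR(Y)$ a cameral algebra.

\begin{lemma}\label{functor}
\textup{(i)} This structure is independent of all choices. So $\sR$ is a functor from marked families to cameral algebras, with isomorphisms as morphisms.

\textup{(ii)} In Theorem \ref{known}\textup{(ii)} take $\Lambda'=k$, and suppose given a point of $\bigcap D_i$ with values in a field $K$. Then the singularities of the fibre $\sX_K$ are marked by the surviving curves, and their cameral algebra is the base change to $K$ of $\sO_{R^h}$ with its subalgebras of $\s_i$-invariants. In particular $\sR$ commutes with extensions of $k$.
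\end{lemma}
\begin{proof}
(i) Suppose first that $Y$ is versal over a power series ring $A$ over $\Lambda$ or $k$. A classifying map to $S$ or $S\otimes k$ is then formally smooth. So $\sR(Y)$ is regular and $\alpha_i$ defines the divisor where $E_i$ survives. By Lemma \ref{inertia}, the group of $A$-automorphisms of $\sR(Y)$ is $W$ and this divisor has inertia group $\{1,\s_i\}$. Therefore
\begin{itemize}
\item[$(*)$] $\sR(Y)_i$ is the ring of invariants of the unique non-trivial $A$-automorphism that fixes pointwise the divisor where $E_i$ survives.
\end{itemize}
This description is intrinsic. Now suppose given two ways of inducing an arbitrary $Y/A$ from a miniversal family. Use the first to write $A$ as a quotient of a power series ring $\widetilde A$ over $\sO_S$; this carries a versal family. By versality the second way extends to $\widetilde A$. The two structures agree over $\widetilde A$, and so over $A$.

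(ii) Spread out to $R_U\to U$ as before. Every $\s_i$ fixes the given point, so the Weyl group of the geometric fibre has order $\#W$. Hence the surviving curves are all of its exceptional curves. The completion of $R_U\otimes K\to U\otimes K$ at the point is the cover attached to a versal deformation of the singularities of $\sX_K$, and $\s_i$ is the automorphism described in $(*)$. Taking $\s_i$-invariants commutes with this flat base change.
\end{proof}

\section{Differential forms and the Coxeter complex}

Put $R_J=\Spec\sO_J=R/W_J$. By Lemma \ref{parabolic}, $\sO$ is free over $\sO_J$. So $\sO_J$ is flat over $\Lambda$ with regular reduction, and is therefore a power series ring over $\Lambda$. It is also free over $\sO_S$. The symbols $T$ and $\Omega$ denote continuous vector fields and $1$-forms relative to $\Lambda$.

By Lemmas \ref{critical} and \ref{inertia}, in codimension one $R\to S$ is ramified exactly over the generic points of $\Delta$, and these have characteristic zero. There it is \'etale locally given by $u=v^2$, where $u$ defines $\Delta$ and $du$ is part of a basis of $\Omega_S$. The ramification of $R\to R_J$ has the same form. Comparing reflexive modules in codimension one gives
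\begin{equation}\label{invariants}
\Omega_R^{W_J}=\Omega_{R_J},\qquad T_R^W=T_S(-\log\Delta).
\end{equation}
The anti-invariants in $\sO$ form a reflexive, and so free, $\sO_S$-module of rank one. The same comparison shows that a generator $\mathfrak d$ of this module generates the different. Put
$$\tau(b)=\sum_{w\in W}w(b/\mathfrak d).$$
Then $(a,b)\mapsto\tau(ab)$ is a perfect $\sO_S$-valued pairing on $\sO$, and $\tau\circ w=\det(w)\tau$. So $\tau(\sO_i)=0$. As $\sO_i$ is a subring and a direct summand of half the rank,
\begin{equation}\label{lagrangian}
\sO_i^\perp=\sO_i,\quad\text{and the same holds after any base change.}
\end{equation}
We also get a perfect pairing $\tau\langle\xi,\omega\rangle$ between the $\sO_S$-modules $T_R$ and $\Omega_R$.

The next lemma is classical over $\mathbb C$; see [Sa80] and [Lo84].

\begin{lemma}\label{liftable}
The Kodaira--Spencer map $\xi\mapsto\xi(F)$ gives an exact sequence
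$$0\to T_R^W\to T_S\to\sO_C\to0.$$
In particular, every element of $T_R^W$ lifts to a vector field on $X$. The morphism $C\to\Delta$ is birational.
\end{lemma}
\begin{proof}
The map is surjective by Nakayama's lemma. Let $C_1$ be a component of $C$ and let $u$ define its image. Since $F$ and its partial derivatives in $x,y,z$ vanish on $C_1$, the non-zero element $\sum g_j\,dt_j$ of $\Omega_S\otimes\sO_{C_1}$ maps to zero in $\Omega_{C_1}$. The map from $C_1$ to its image is generically \'etale, so generically this element is a non-zero multiple of $du$. As $C_1$ is integral, $\xi(F)$ vanishes on $C_1$ if and only if $\xi(u)\in(u)$. So the kernel is $T_S(-\log\Delta)$. The quotient $T_S/T_S(-\log\Delta)$ has length one at each generic point of $\Delta$, which gives the birationality.
\end{proof}

\begin{proposition}\label{summand}
$T_R^W$ is a direct summand of the $\sO_S$-module $T_R$.
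\end{proposition}
\begin{proof}
Put $N=(\sO\otimes_{\sO_S}T_S)/T_R$. This is a torsion $\sO$-module of projective dimension one, so is Cohen--Macaulay of dimension $\dim S-1$. Its associated primes are the divisors over $\Delta$, and it has length one at each of them.

Let $Z=R\times_SC$. Since $\sO\cdot T_R^W\subseteq T_R$, Lemma \ref{liftable} exhibits $N$ as a quotient of the $\sO$-module $\sO_Z$. Localize at the generic points of $\Delta$. Since $C\to\Delta$ is birational, $\sO_Z$ becomes a product of local rings of length two, one for each divisor over $\Delta$, and $N$ becomes the product of their residue fields. Now $N$ embeds in this localization. So does $\sO_{Z_{\rm red}}$, because $Z$ is flat over $C$. Hence $N=\sO_{Z_{\rm red}}$ as quotients of $\sO_Z$.

Thus $N$ is a faithful finite $\sO_C$-algebra that is Cohen--Macaulay of dimension $\dim C$. Since $C$ is regular, $N$ is locally free over $\sO_C$, and so is $N/\sO_C$. Therefore $N/\sO_C$ has projective dimension at most one over $\sO_S$. The snake lemma gives an exact sequence
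$$0\to T_R/T_R^W\to(\sO/\sO_S)\otimes_{\sO_S}T_S\to N/\sO_C\to0.$$
The middle term is free, so the first is too.
\end{proof}

\begin{theorem}\label{exact}
The sequence of free $\sO_S$-modules
$$\bigoplus_{\#J=2}\Omega_{R_J}\to\bigoplus_{i\in\Sigma}\Omega_{R_i}\to\Omega_R\to\Hom_{\sO_S}(T_R^W,\sO_S)\to0$$
is exact. Here the first map is a difference of inclusions on each summand, the second is the sum of the inclusions and the third is given by $\tau\langle\ ,\ \rangle$.
\end{theorem}
\begin{proof}
By Proposition \ref{summand} the last map is surjective and its kernel $\Omega'$ is a direct summand. As $\tau(\sO_i)=0$, it contains each $\Omega_{R_i}$.

Let $V$ be the real reflexion representation. The faces of the chambers are the cells, other than the base point, of a $W$-equivariant cell structure on the sphere $V\cup\{\infty\}$. Let $K_\bullet$ be its reduced chain complex, so that $K_{r-j}=\bigoplus_{\#J=j}\Z[W/W_J]$. By \eqref{invariants} the complex $L_\bullet$ defined by $L_j=\Hom_W(K_{r-j},\Omega_R)$ has terms
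$$L_j=\bigoplus_{\#J=j}\Omega_{R_J},$$
and its differentials are alternating sums of inclusions. Let $L'_\bullet$ be obtained by replacing $L_0=\Omega_R$ by $\Omega'$. It is a direct summand of $L_\bullet$, and we shall prove that it is exact.

The only homology of $K_\bullet$ is the character $\det$ in degree $r$. So $L_\bullet\otimes\mathbb Q$ is exact in positive degrees, and the image of $L_1\otimes\mathbb Q$ is the sum of the isotypic components of $\Omega_R\otimes\mathbb Q$ other than that of $\det$. This sum is $\Omega'\otimes\mathbb Q$, since the pairing transforms by $\det$. Hence $L'_\bullet\otimes\mathbb Q$ is exact.

Suppose that $L'_\bullet$ is not exact, and let $\mathfrak p$ be a minimal prime in the support of its homology, of height $h$. Then $\mathfrak p$ has positive residue characteristic, so has codimension $h-1$ in its fibre over $\Spec\Lambda$. Let $q\in R$ lie over $\mathfrak p$. By Lemma \ref{inertia}, $W_q$ is a reflexion group whose fixed subspace in $V$ has codimension $m\le h-1$.

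Let $A$ be the strict henselization of $\sO_S$ at $\mathfrak p$. The group $W$ permutes the local factors of $\sO\otimes A$ transitively, with stabilizer $W_q$. So $\Omega_R\otimes A$ is coinduced from an $A[W_q]$-module $M$, and
$$L_j\otimes A=\Hom_{W_q}(K_{r-j},M).$$
The faces of the chambers of $W_q$ give a second $W_q$-equivariant cell structure on the sphere, and all these faces have dimension at least $r-m$. By equivariant cellular approximation [tD87, II.2], the two reduced chain complexes are homotopy equivalent over $\Z[W_q]$. So $L_\bullet\otimes A$ is homotopy equivalent to a complex concentrated in degrees $0,\dots,m$.

It follows that $H_j(L'_\bullet\otimes k(\mathfrak p))=0$ for $j>m$. So the minimal free model of $(L'_\bullet)_{\mathfrak p}$ has length at most $m<h$, and its homology has finite length. By the acyclicity lemma [PS73] it is a resolution of its $H_0$. But a non-zero module of finite length over a regular local ring of dimension $h$ has projective dimension $h$. So $(L'_\bullet)_{\mathfrak p}$ is exact, a contradiction.
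\end{proof}

\section{Versality}\label{versality}

By Lemma \ref{parabolic} a cameral algebra $B$ gives a commutative diagram $(B_J)_{J\subseteq\Sigma}$ of finite flat algebras, compatibly with base change. We allow arbitrary liftings of this diagram by flat algebras; it will turn out that they are all cameral.

\begin{theorem}\label{versal}
Suppose that $A'\to A$ is a surjection of base rings, with $A$ Artinian.

\textup{(i)} If $Y$ is a marked family over $A$, then every flat lifting of the diagram $(\sR(Y)_J)$ to $A'$ is induced by a lifting of $Y$.

\textup{(ii)} Suppose that $Y_1,Y_2$ are marked families over $A'$ and that $\psi:\sR(Y_1)\cong\sR(Y_2)$ is a cameral isomorphism. Then any isomorphism of the families over $A$ that induces $\psi\otimes A$ lifts to one that induces $\psi$.

In particular $X_s$ and $\sR(X_s)$ have isomorphic deformation functors, and $\sO$ is the miniversal deformation of $\sR(X_s)$.
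\end{theorem}
\begin{proof}
Write $\bar B=\sR(X_s)=\sO\otimes_{\sO_S}k$, and use a bar for reduction to $\bar B$. For $X_s$ and for the diagram $(\bar B_J)$, let $T^1$ denote the space of deformations over $k[\ve]$ and $T^0$ the space of infinitesimal automorphisms. We shall show that
\begin{equation}\label{tangent}
T^1(X_s)\to T^1(\bar B)\ \text{is bijective},\qquad T^0(X_s)\to T^0(\bar B)\ \text{is surjective}.
\end{equation}
This is enough. By passage to the limit we can assume that $A'\to A$ is a small extension, with kernel $I$. Both deformation problems satisfy the Rim--Schlessinger gluing condition. So in each the liftings of an object, if there are any, form a torsor under $T^1\otimes I$, and the automorphisms of a lifting form the group $T^0\otimes I$. Hypersurfaces always lift, so surjectivity on $T^1$ gives (i). In (ii), injectivity on $T^1$ shows that the isomorphism lifts, and surjectivity on $T^0$ lets us correct the lifting so that it induces $\psi$.

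In the next two lemmas we use $\tau\langle\ ,\ \rangle$ to identify
$$\Der_\Lambda(\sO,\bar B)=T_R\otimes_{\sO_S}k=\Hom_{\sO_S}(\Omega_R,k).$$

\begin{lemma}
$T^1(X_s)\to T^1(\bar B)$ is surjective.
\end{lemma}
\begin{proof}
Let $(B'_J)$ be a deformation over $k[\ve]$, and put $B'=B'_\emptyset$. A map of free $k[\ve]$-modules that is injective modulo $\ve$ is split injective. Apply this to $B'_J\to B'$ and then to $B'/B'_J\to\bigoplus_{i\in J}B'/B'_i$. We find that $B'_J$ is a direct summand of $B'$ and equals $\bigcap_{i\in J}B'_i$.

Since $\sO$ is a power series ring, $\sO\to\bar B$ lifts to a homomorphism $\phi:\sO\to B'$. For $J\ne\emptyset$ define $\theta_J:\sO_J\to\bar B/\bar B_J$ by
$$\phi(b)\equiv\ve\,\theta_J(b)\pmod{B'_J}.$$
Since $B'_J$ is a subring, $\theta_J$ is a derivation. As $\tau(\bar B_J)=0$, it gives an $\sO_S$-linear map
$$\lambda_J:\Omega_{R_J}\to k,\qquad a\,db\mapsto\tau(\bar a\,\theta_J(b)).$$
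If $i\in J$ then $\lambda_i$ restricts to $\lambda_J$. By Theorem \ref{exact} the $\lambda_i$ define a functional on the direct summand $\Omega'$ of $\Omega_R$. Extend it to $\Omega_R$ and let $\theta:\sO\to\bar B$ be the corresponding derivation. Then $\tau(\bar a\,\theta(b))=\tau(\bar a\,\theta_i(b))$ for all $a,b\in\sO_i$. By \eqref{lagrangian}, $\theta(b)\equiv\theta_i(b)$ modulo $\bar B_i$.

So the homomorphism $\phi-\ve\theta$ maps each $\sO_i$ into $B'_i$, and hence each $\sO_J$ into $B'_J$. In particular it maps $\sO_S$ into $k[\ve]$. The induced maps $\sO_J\otimes_{\sO_S}k[\ve]\to B'_J$ are isomorphisms, since they are so modulo $\ve$.
\end{proof}

\begin{lemma}
Suppose that $X_v$ is the deformation given by a tangent vector $v$ of $S$. Then every trivialization of the deformation $\sR(X_v)$ is induced by a trivialization of $X_v$.
\end{lemma}
\begin{proof}
A trivialization is a homomorphism $\sO\to\bar B[\ve]$, $b\mapsto\bar b+\ve\theta(b)$, where the derivation $\theta$ extends $v$ and maps each $\sO_i$ into $\bar B_i$. The functional corresponding to $\theta$ kills every $\Omega_{R_i}$. By Theorem \ref{exact}, $\theta$ is the reduction of some $\xi\in T_R^W$.

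By Lemma \ref{liftable}, the automorphism $1+\ve\xi$ of $S[\ve]$ lifts to $X[\ve]$. This lifting induces an infinitesimal automorphism of $R[\ve]$. It must be $1+\ve\xi$, because $R\to S$ is generically \'etale and so a vector field on $S$ has at most one extension to $R$. Restriction to $\Spec k[\ve]\subset S[\ve]$ gives the required trivialization of $X_v$.
\end{proof}

The last lemma gives injectivity on $T^1$ and, for $v=0$, surjectivity on $T^0$. So \eqref{tangent}, and the theorem, are proved.
\end{proof}

\begin{remark}\label{equivariant}
Suppose that $X_s$ is weighted homogeneous, and consider graded deformations over the rings $k[t]/(t^n)$, with $t$ homogeneous. Graded liftings and their graded automorphisms are governed in the same way by the parts of degree zero of $T^1\otimes I$ and $T^0\otimes I$, and graded hypersurfaces have graded liftings. The maps in \eqref{tangent} are $\Gm$-equivariant by functoriality, so \eqref{tangent} holds in each degree. Hence Theorem \ref{versal} holds for these rings with all objects and isomorphisms graded.
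\end{remark}

\section{Degeneration to the cohomology of the flag variety}\label{degen}

In this section and the next the diagram is connected. Call a cameral $k$-algebra \emph{standard} if it is given a $\Z$-grading for which every $B_i$ is graded and every $\vp_i$ can be chosen homogeneous of degree $1$.

For example, let $G$ be the simply connected complex group of the given type. The cohomology ring $H^*(G/P_\emptyset,k)$ of the complete flag variety, with degrees halved and with the subrings $H^*(G/P_i,k)$, is standard. Indeed, the $\pd_i$ are the usual divided differences, they satisfy the braid relations, and the $e\pd_w$ are dual to the Schubert basis [BGG73], [Dm73]. Here $B_J=H^*(G/P_J,k)$.

\begin{proposition}\label{unique}
Any two standard cameral $k$-algebras are isomorphic as graded cameral algebras. Every graded cameral automorphism of one has the form $b\mapsto\lambda^{\deg b}b$ with $\lambda\in k^*$.
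\end{proposition}
\begin{proof}
Each $\pd_i$ has degree $-1$, so the basis $(\xi_w)$ dual to $(e\pd_w)$ is homogeneous, with $\deg\xi_w=\ell(w)$. Hence there is nothing in negative degrees, the part of degree $0$ is $k$, and each $\pd_i$ is unique up to a scalar. An element of positive degree is determined by its images under the $\pd_i$.

Take $\vp_i=\xi_{\s_i}$, so that $\pd_i\vp_j=\delta_{ij}$. Put $\vp_i'=\s_i\vp_i$ and, for $i\ne j$, $c_{ij}=\pd_i\vp_j'=-\pd_i\alpha_j$. Note that $\pd_i\vp_i'=-1$ and that, by \eqref{leibniz}, $\pd_i\pd_j(\vp_j^2)=c_{ij}$. By (C2) and homogeneity, each braid relation holds among the $\pd_i$ up to a non-zero scalar.

Suppose that $i\ne j$ are not adjacent. Evaluating the relation on $\vp_i\vp_j$ shows that $\pd_i\pd_j=\pd_j\pd_i$, and evaluating it on $\vp_j^2$ gives $c_{ij}=0$.

Suppose that they are adjacent, and write $\pd_i\pd_j\pd_i=u\,\pd_j\pd_i\pd_j$. The element $z=\xi_{\s_j\s_i}$ satisfies $\pd_iz=\vp_j$ and $\pd_jz=0$. So $\pd_j(z\vp_i)=0$, while
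$$z\vp_i\ \stackrel{\pd_i}{\longmapsto}\ \vp_j\vp_i'+z\ \stackrel{\pd_j}{\longmapsto}\ c_{ji}\vp_j'+\vp_i'\ \stackrel{\pd_i}{\longmapsto}\ c_{ji}c_{ij}-1.$$
Hence $c_{ij}c_{ji}=1$. Next, $\pd_i(z\vp_j)=\vp_j^2$ and $\pd_j(z\vp_j)=z$, so evaluating the relation on $z\vp_j$ gives $u=c_{ij}$.

Replacing each $\pd_i$ by $\lambda_i\pd_i$ multiplies $c_{ij}$ by $\lambda_i/\lambda_j$. As the diagram is a tree we can arrange that $c_{ij}=1$ for all adjacent $i,j$, and this normalizes the $\pd_i$ up to one common scalar. They now satisfy the braid relations. So $\pd_i\xi_w$ is $\xi_{w\s_i}$ if $\ell(w\s_i)<\ell(w)$ and is zero otherwise, and $\alpha_j=2\vp_j-\sum\vp_i$, the sum over the neighbours of $j$.

Given two normalized algebras, the linear map matching the bases $(\xi_w)$ therefore commutes with the $\pd_i$ and matches the $\alpha_i$. It is multiplicative, by \eqref{leibniz} and induction on the degree. Finally, a graded automorphism rescales the normalized $\pd_i$ by a common scalar. After composition with some $b\mapsto\lambda^{\deg b}b$ it commutes with them, and then it fixes every $\xi_w$.
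\end{proof}

Now let $B$ be any cameral $k$-algebra. Define ideals $\Fil^n=\{b\mid\sH_{\le n-1}b\subseteq\m_B\}$ for $n\ge1$, and put $\Fil^n=B$ for $n\le0$. They are preserved by cameral isomorphisms. Put
$$\Rees(B)=\bigoplus_{n\in\Z}\Fil^nt^{-n}\subset B[t^{\pm1}],\qquad\Rees(B)_i=\Rees(B)\cap B_i[t^{\pm1}],$$
where $B$ has degree $0$ and $t$ has degree $-1$.

\begin{lemma}\label{rees}
\textup{(i)} $\Rees(B)$ is a graded $k[t]$-algebra, free of rank $\#W$. Its reduction modulo $t^n$ is cameral for each $n$, its reduction modulo $t$ is standard, and its reduction modulo $t-1$ is $B$.

\textup{(ii)} Conversely, suppose that $\sB$ is a graded finite free $k[t]$-algebra with graded subalgebras $\sB_i$ that are direct summands. If $\sB/t\sB$ is standard and $B=\sB/(t-1)\sB$ is cameral, then $\sB=\Rees(B)$.
\end{lemma}
\begin{proof}
(i) By Lemma \ref{basis}, $\Fil^n$ is the common kernel of the $e\pd_w$ with $\ell(w)<n$. So, for $n\ge1$, an element $b$ lies in $\Fil^n$ if and only if $b\in\m_B$ and $\pd_ib\in\Fil^{n-1}$ for all $i$. Since $\alpha_i\in\Fil^1=\m_B$, formula \eqref{leibniz} gives $\Fil^a\Fil^b\subseteq\Fil^{a+b}$ by induction on $a+b$. So $\Rees(B)$ is an algebra.

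It contains $\vp_i/t$ and is preserved by $t\pd_i$. So it is free over $\Rees(B)_i$ on $1,\vp_i/t$, with associated operator $t\pd_i$. In $B$, each side of a braid relation among the $\pd_i$ is a $B$-linear combination of subwords of the other side. Multiplying by $t^2$ or $t^3$ gives the same statement for the $t\pd_i$, which is (C2). The functionals induced on $\Rees(B)/t=\gr B$ by the operators $t^{\ell(w)}\pd_w$ are a basis of its dual, by the description of $\Fil^n$. This gives (C3).

(ii) $\sB$ is the Rees algebra of the filtration of $B$ by the images $I^n$ of its homogeneous parts. Here $I^0=B$, and $I^1$ is a nilpotent ideal of codimension one. By the graded Nakayama lemma $\sB=\sB_i\oplus\sB_i\vp_i$ with $\deg\vp_i=1$. So $\pd_iI^n\subseteq I^{n-1}$, and therefore $I^n\subseteq\Fil^n$. Both have codimension $\#\{w\mid\ell(w)<n\}$, so they are equal. The subalgebras agree because they are direct summands that agree after inverting $t$.
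\end{proof}

\section{The Torelli theorem}

We use the weighted homogeneous equations $f_0$ of [SB21, \S4].
\begin{center}
\begin{tabular}{cccc}
Type&$f_0$&degrees of $x,y,z$&$\deg f_0$\\ \hline
$A_n$&$xy+z^{n+1}$&$1,n,1$&$n+1$\\
$D_{2n}$&$x^2+yz^2+y^nz$&$2n-1,2,2n-2$&$4n-2$\\
$D_{2n+1}$&$x^2+yz^2+xy^n$&$2n,2,2n-1$&$4n$\\
$E_6$&$x^2+xz^2+y^3$&$6,4,3$&$12$\\
$E_7$&$x^2+y^3+yz^3$&$9,6,4$&$18$\\
$E_8$&$x^2+y^3+z^5$&$15,10,6$&$30$
\end{tabular}
\end{center}
Over every field, $f_0$ defines an RDP $X_0$ of the stated type whose exceptional curves are projective lines. Fix a marking, and put $H=\sR(X_0)$.

\begin{lemma}\label{standard}
The grading makes $H$ a standard cameral algebra.
\end{lemma}
\begin{proof}
$\Gm$ acts on the miniversal deformation and on $\sO$, commuting with $W$. The residue of $dx\,dy\,dz/f_0$ has degree $1$ and trivializes the canonical sheaf of the resolution. So it identifies the normal bundle $N_{E_i}$ with $\omega_{E_i}$, with a shift of degree. The normal line to $D_i$ at the closed point is $H^1(E_i,N_{E_i})$, while $H^1(E_i,\omega_{E_i})$ has degree $0$. Hence $D_i$ has a homogeneous equation $a_i$ of degree $1$, as is also shown in [SB21, \S4]. The operator $a_i^{-1}(1-\s_i)$ has degree $-1$ and is a unit multiple of $\pd_i$. On $H$ it has kernel $H_i$ and takes a unit value, so takes a unit value on an element of degree $1$. This element serves as $\vp_i$.
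\end{proof}

With Proposition \ref{unique} this recovers, over $k$, the isomorphism of [SB21] between $H$ and the cohomology of the flag variety.

Call a polynomial $F=f_0+tf_1+\dots+t^Nf_N$ \emph{admissible} if each $f_j\in k[x,y,z]$ is homogeneous of degree $\deg f_0+j$. So $F$ is homogeneous when $\deg t=-1$. Every formal graded deformation $\sum_{j\ge0}t^jf_j$ of $X_0$ is isomorphic to an admissible one: the Tjurina ideal of $f_0$ contains all forms of large degree, so the terms with $j$ large can be removed one after another.

Applying $\sR$ to the reductions of $F$ modulo the powers of $t$ gives a compatible system of graded cameral algebras. They are the reductions of a unique graded finite free $k[t]$-algebra $\sB_F$, with graded subalgebras, and $\sB_F/t\sB_F=H$. Let $X_F$ be the completion at the origin of the surface $F|_{t=1}=0$.

\begin{lemma}\label{compare}
$X_F$ is an RDP with a marking induced from that of $X_0$, and $\sB_F=\Rees(\sR(X_F))$. A graded isomorphism between the formal marked families defined by $F$ and $F'$ gives, at $t=1$, a marked isomorphism $X_F\cong X_{F'}$, compatibly with these identifications.
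\end{lemma}
\begin{proof}
By semicontinuity and the $\Gm$-action, the origin is an isolated singular point of the fibre $t=1$. Choose a polynomial $g$ with $g(0)=1$ that vanishes at the other singular points of this fibre, and invert its homogenization of degree $0$. This gives an equivariant affine family over $\mathbb A^1=\Spec k[t]$ that is singular exactly along the zero section. Its fibres have RDPs, as this is an open condition. Let $Z\to\mathbb A^1$ be its space of resolutions. Its completed local ring over $t=0$ is $\widehat\sB=\sB_F\otimes_{k[t]}k[[t]]$.

The degrees in $\sB_F$ are bounded above, and $\sB_F$ has a basis consisting of $1$ and elements of positive degree. So the elements of positive degree generate a nilpotent ideal with quotient $k[t]$. The \'etale map $\Spec\widehat\sB\to Z\times_{\mathbb A^1}\Spec k[[t]]$ is therefore bijective on geometric points, and so is an isomorphism. Over $t\ne0$ the action makes $Z$ a product. It follows by flat descent that $Z$ is finite over $\mathbb A^1$. Its coordinate ring is graded with completion $\widehat\sB$, so $Z=\Spec\sB_F$. In particular the scheme of resolutions of $X_F$ is $\Spec\sB_F/(t-1)$.

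Put $K=k((t))$. The action of $t\in\Gm(K)$ identifies the generic fibre of the family with the base change to $K$ of the fibre $t=1$. The $\alpha_i$ can be taken of degree $1$, so they vanish at the $K$-point of $\Spec\widehat\sB$. Embed the family in a versal one over a smooth $k$-scheme and apply Lemma \ref{functor}(ii). It shows that $X_F\otimes K$ is marked by the surviving curves, and that its cameral algebra is $(\sB_F/(t-1))\otimes K$.

The extension $K/k$ is regular, and a projective $k$-curve with a $K$-point has a $k$-point. So the marking descends to $k$. The equality of cameral structures descends too, and Lemma \ref{rees}(ii) gives $\sB_F=\Rees(\sR(X_F))$.

A graded isomorphism of formal families sends $x$ to a series $\sum t^j\phi_j$ with $\phi_j$ homogeneous of degree $\deg x+j$, and similarly for $y,z$. So it is an isomorphism of the completions along the whole zero section. It therefore induces an equivariant isomorphism of the spaces $Z$ over $\mathbb A^1$, which restricts to the induced isomorphisms both modulo $t^n$ and at $t=1$. It matches the surviving curves because it does so at $t=0$.
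\end{proof}

\begin{lemma}\label{normalform}
Every marked RDP $Y$ over $k$ is isomorphic to some $X_F$.
\end{lemma}
\begin{proof}
In type $A$ the quadratic part of the equation contains a hyperbolic plane, because the exceptional curves are copies of $\PP^1_k$. The splitting lemma gives an equation $xy+g(z)$, and absorbing a unit into $x$ gives $f_0$. Exchanging $x$ and $y$ reverses the marking.

In types $D$ and $E$ we use a description of the associated graded ring that is familiar from [Pi77] and [TW89]. Let $E_0$ be the central curve and $P_1,P_2,P_3$ the points where the other curves meet it. Filter $\sO_Y$ by the ideals $I^n$ of functions that vanish to order at least $n$ along $E_0$. Let $Z_n$ be the least effective exceptional cycle in which $E_0$ has coefficient $n$ and such that $Z_n\cdot E_j\le0$ for all the other curves $E_j$. Then $I^n=H^0(\sO(-Z_n))$ and $I^{n+1}=H^0(\sO(-Z_n-E_0))$, where the sheaves are on the resolution. We claim that
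$$I^n/I^{n+1}=H^0(E_0,\sO(-Z_n)|_{E_0}).$$
If $Z_n\cdot E_0>0$ then both sides vanish. Otherwise $\sO(-Z_n)$ is nef, so is generated by its sections [Li69, Theorem 12.1]. Then $\sO(-Z_n-E_0)$ is a quotient of a sum of copies of $\sO(-E_0)$. Since $H^1(\sO(-E_0))=0$ and $H^2$ vanishes on coherent sheaves, $H^1(\sO(-Z_n-E_0))=0$, and the claim follows.

So $\gr\sO_Y$ is the subring of $\bigoplus H^0(E_0,N_{E_0}^{-n})$ defined by orders of vanishing at $P_1,P_2,P_3$ that depend only on the diagram. Since $(E_0,P_1,P_2,P_3)\cong(\PP^1_k,0,1,\infty)$, this ring is independent of $Y$.

For $Y=X_0$ the group $\Gm$ fixes three points of $E_0$, so acts trivially on it, and acts on its conormal bundle with some weight $a$. The degree of a homogeneous function is $a$ times its order along $E_0$. The degrees of $x,y,z$ have no common factor, so $a=1$. Therefore, for every $Y$,
$$\gr\sO_Y\cong k[x,y,z]/(f_0).$$
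Lifting $x,y,z$ gives an equation for $Y$ of the form $f_0+(\text{terms of higher degree})$, so that $Y\cong X_F$ for some $F$. Finally, every symmetry of the diagram is realized by an automorphism of $E_0$ that permutes the $P_j$, and so by a graded automorphism of $k[x,y,z]/(f_0)$. Using it to change the generators changes the induced marking by that symmetry. So every marking occurs.
\end{proof}

\begin{theorem}\label{torelli}
Suppose that $A$ is a base ring.

\textup{(i)} Every cameral $A$-algebra is isomorphic to $\sR(X)$ for some marked family $X$ over $A$.

\textup{(ii)} For marked families $X_1,X_2$ over $A$, every cameral isomorphism $\sR(X_1)\cong\sR(X_2)$ is induced by an isomorphism of marked families.
\end{theorem}
\begin{proof}
By Theorem \ref{versal}, applied to $A\to k$, we can assume that $A=k$.

(i) Let $B$ be a cameral $k$-algebra. By Lemmas \ref{rees} and \ref{standard} and Proposition \ref{unique}, $\Rees(B)$ is a graded deformation of $H$. By Remark \ref{equivariant}, its reductions modulo the powers of $t$ come from a formal graded deformation of $X_0$, which we can take to be an admissible $F$. Then $\Rees(B)\cong\sB_F$. Setting $t=1$ and using Lemma \ref{compare} gives $B\cong\sR(X_F)$.

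(ii) By Lemma \ref{normalform} we can assume that $X_1=X_F$ and $X_2=X_{F'}$. The given isomorphism $\psi$ preserves the filtrations $\Fil^n$. By Lemma \ref{compare} it extends to a graded isomorphism $\widetilde\psi:\sB_F\cong\sB_{F'}$. By Proposition \ref{unique}, the automorphism of $H$ obtained at $t=0$ is induced by an element of $\Gm(k)$ acting on $X_0$. By Remark \ref{equivariant} this automorphism of $X_0$ lifts, order by order, to a graded isomorphism of the formal families that induces $\widetilde\psi$. By Lemma \ref{compare} its value at $t=1$ is a marked isomorphism $X_F\cong X_{F'}$ that induces $\psi$.
\end{proof}

\begin{corollary}\label{converse}
Suppose that $W$ acts on $B$ as in Lemma \ref{criterion}. Then there is a marked family $X$ over $B^W$, unique up to isomorphism, such that the $B^W$-algebras $\sR(X)$ and $B$ are $W$-equivariantly isomorphic.
\end{corollary}
\begin{proof}
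$B$ is cameral by Lemma \ref{criterion}. For a cameral algebra that is a domain, and on which $\s_i\ne1$, the subalgebra $B_i$ and the involution $\s_i$ determine each other. So an isomorphism $\sR(X)\cong B$ is equivariant if and only if it is cameral, and Theorem \ref{torelli} applies.
\end{proof}

\begin{corollary}\label{flag}
The diagram $J\mapsto H^*(G/P_J,k)$ has unobstructed flat deformations over $\Lambda$. Its miniversal deformation is the diagram $J\mapsto\sO^{W_J}$ attached to the miniversal deformation of $X_0$.
\end{corollary}
\begin{proof}
Combine Proposition \ref{unique}, Lemma \ref{standard} and Theorem \ref{versal}.
\end{proof}

\begin{remark}
(1) Artin's list [Ar77] now counts cameral algebras. For example, over an algebraically closed field of characteristic $2$, $3$ or $5$ there are exactly $5$, $3$ or $2$ of type $E_8$, respectively.

(2) The hypothesis on the exceptional curves cannot be dropped from Theorem \ref{torelli}. Over $\mathbb R$ the cones $xy+z^2=0$ and $x^2+y^2+z^2=0$ both have $\Spec\mathbb R[\ve]$ as their scheme of resolutions.
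\end{remark}

\section{Rational singularities}

Suppose that $X_s$ is an affine surface over $k$ with rational singularities, that its minimal resolution $\widetilde X_s$ is smooth over $k$ and, as in [SB21], that the geometric $(-2)$-curves on $\widetilde X_s$ are copies of $\PP^1_k$. Let $W$ be their Weyl group. Let $S$ be the complete local base of a versal deformation $X$ of $X_s$ over $\Lambda$, and let $R\to S$ be the completion of Artin's space of resolutions.

\begin{theorem}\label{rational}
The scheme-theoretic image $P$ of $R$ in $S$, which is the Artin component, is formally smooth over $\Lambda$ and equals $R/W$. The $\sO_P$-algebra $\sO_R$ is cameral, and is a versal deformation of its closed fibre.
\end{theorem}
\begin{proof}
Let $\widetilde X_s\to Y_s\to X_s$ be the factorization obtained by contracting the $(-2)$-curves. Since the singularities are rational, deformations blow down along both morphisms [Wa76]. For an Artinian base ring $A$, let $Q(A)$ be the set of points of $S(A)$ together with an isomorphism class of morphisms $Y\to X_A$ that lift $Y_s\to X_s$, with $Y$ flat over $A$.

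The map $Q(A)\to S(A)$ is injective. This is Lipman's argument [Li79], which we recall. The sheaf $\omega_{Y_s}$ is invertible and positive on every exceptional curve. So it is very ample and has no $H^1$ [Li69, Theorem 12.1]. By rationality it has the same sections as its restriction to the smooth locus $U$ of $X_s$. Induction on the length of $A$ gives $H^0(Y,\omega_{Y/A})=H^0(U_A,\omega_{U_A/A})$, and shows that this module maps onto $H^0(Y_s,\omega_{Y_s})$. So generators of it embed $Y$ in a projective space over $X_A$. The image is the schematic closure of $U_A$, which depends only on $X_A$.

The objects classified by $Q$ have no non-trivial automorphisms and glue along fibre products of Artinian rings. So $Q$ is pro-representable, by a closed subscheme of $S$. The map $Q\to\Def_{Y_s}$ is smooth because $S$ is versal. The map from $\Def_{Y_s}$ to the deformations of the RDPs of $Y_s$ is smooth because $H^2$ of every coherent sheaf on $Y_s$ vanishes. Hence $Q$ is formally smooth over $\Lambda$ and carries a versal marked family $Y$ of RDPs.

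By blowing down, a resolution of $X_A$ is the same thing as a point of $Q(A)$ over the given point of $S(A)$ together with a resolution of the corresponding family of RDPs. So $\sO_R=\sR(Y)$. This is cameral over $\sO_Q$, and in particular faithfully flat, so that $P=Q$. It is a flat base change of the miniversal cover of Section \ref{simul}, so $P=R/W$, and it is versal by Theorem \ref{versal}.
\end{proof}

\begin{thebibliography}{HMSZ14}

\bibitem[Ar70]{Ar70} M.~Artin, \emph{Algebraization of formal moduli II. Existence of modifications}, Ann. of Math. \textbf{91} (1970), 88--135.

\bibitem[Ar74]{Ar74} M.~Artin, \emph{Algebraic construction of Brieskorn's resolutions}, J. Algebra \textbf{29} (1974), 330--348.

\bibitem[Ar77]{Ar77} M.~Artin, \emph{Coverings of the rational double points in characteristic $p$}, in Complex analysis and algebraic geometry, Iwanami Shoten, 1977, 11--22.

\bibitem[BGG73]{BGG73} I.N.~Bernstein, I.M.~Gel'fand and S.I.~Gel'fand, \emph{Schubert cells and cohomology of the spaces $G/P$}, Russian Math. Surveys \textbf{28} (1973), 1--26.

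\bibitem[Br70]{Br70} E.~Brieskorn, \emph{Singular elements of semi-simple algebraic groups}, Proc. ICM Nice 1970, vol.~2, 279--284.

\bibitem[BR75]{BR75} D.~Burns and M.~Rapoport, \emph{On the Torelli problem for k\"ahlerian K3 surfaces}, Ann. Sci. ENS \textbf{8} (1975), 235--273.

\bibitem[Dm73]{Dm73} M.~Demazure, \emph{Invariants sym\'etriques entiers des groupes de Weyl et torsion}, Invent. Math. \textbf{21} (1973), 287--301.

\bibitem[De]{De} E.~Dewey, \emph{Characteristic classes of cameral covers}, arXiv:1511.07410.

\bibitem[tD87]{tD87} T.~tom Dieck, \emph{Transformation groups}, de Gruyter, 1987.

\bibitem[DG02]{DG02} R.~Donagi and D.~Gaitsgory, \emph{The gerbe of Higgs bundles}, Transform. Groups \textbf{7} (2002), 109--153.

\bibitem[GS]{GS} I.~Grojnowski and N.I.~Shepherd-Barron, \emph{Del Pezzo surfaces as Springer fibres for exceptional groups}, arXiv:1507.01872.

\bibitem[HMSZ14]{HMSZ14} A.~Hoffnung, J.~Malag\'on-L\'opez, A.~Savage and K.~Zainoulline, \emph{Formal Hecke algebras and algebraic oriented cohomology theories}, Selecta Math. \textbf{20} (2014), 1213--1245.

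\bibitem[KK86]{KK86} B.~Kostant and S.~Kumar, \emph{The nil Hecke ring and cohomology of $G/P$ for a Kac--Moody group $G$}, Adv. Math. \textbf{62} (1986), 187--237.

\bibitem[Ko]{Ko} J.~Kountouridis, \emph{Monodromy of rational singularities on surfaces in mixed characteristic}, arXiv:2312.09175.

\bibitem[Li69]{Li69} J.~Lipman, \emph{Rational singularities, with applications to algebraic surfaces and unique factorization}, Publ. Math. IHES \textbf{36} (1969), 195--279.

\bibitem[Li79]{Li79} J.~Lipman, \emph{Double point resolutions of deformations of rational singularities}, Compositio Math. \textbf{38} (1979), 37--42.

\bibitem[Lo84]{Lo84} E.~Looijenga, \emph{Isolated singular points on complete intersections}, LMS Lecture Notes \textbf{77}, Cambridge Univ. Press, 1984.

\bibitem[PS73]{PS73} C.~Peskine and L.~Szpiro, \emph{Dimension projective finie et cohomologie locale}, Publ. Math. IHES \textbf{42} (1973), 47--119.

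\bibitem[Pi77]{Pi77} H.~Pinkham, \emph{Normal surface singularities with $\mathbb C^*$ action}, Math. Ann. \textbf{227} (1977), 183--193.

\bibitem[Sa80]{Sa80} K.~Saito, \emph{Theory of logarithmic differential forms and logarithmic vector fields}, J. Fac. Sci. Univ. Tokyo \textbf{27} (1980), 265--291.

\bibitem[SB01]{SB01} N.I.~Shepherd-Barron, \emph{On simple groups and simple singularities}, Israel J. Math. \textbf{123} (2001), 179--188.

\bibitem[SB21]{SB21} N.I.~Shepherd-Barron, \emph{Weyl group covers for Brieskorn's resolutions in all characteristics and the integral cohomology of $G/P$}, Michigan Math. J. \textbf{70} (2021); arXiv:1711.10439.

\bibitem[Sl80]{Sl80} P.~Slodowy, \emph{Simple singularities and simple algebraic groups}, Lecture Notes in Math. \textbf{815}, Springer, 1980.

\bibitem[TW89]{TW89} M.~Tomari and K.-i.~Watanabe, \emph{Filtered rings, filtered blowing-ups and normal two-dimensional singularities with ``star-shaped'' resolution}, Publ. RIMS \textbf{25} (1989), 681--740.

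\bibitem[Wa76]{Wa76} J.M.~Wahl, \emph{Equisingular deformations of normal surface singularities I}, Ann. of Math. \textbf{104} (1976), 325--356.

\bibitem[Wa79]{Wa79} J.M.~Wahl, \emph{Simultaneous resolution and discriminantal loci}, Duke Math. J. \textbf{46} (1979), 341--375.

\bibitem[Wi80]{Wi80} K.~Wirthm\"uller, \emph{Singularities determined by their discriminant}, Math. Ann. \textbf{252} (1980), 237--245.

\end{thebibliography}
\end{document}
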